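\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\map}{\dashrightarrow}
\DeclareMathOperator{\Zero}{Zero}
\DeclareMathOperator{\Pole}{Pole}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{A short proof that the topology determines a variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koll\'ar proved that, in characteristic 0, a normal, projective variety of dimension at least 4 can be recovered from its Zariski topology, and that dimension 3 suffices over finitely generated fields. We give a short proof, based on Bertini's theorem and the Lefschetz theorem for class groups. It works in dimension at least 3 over every field of characteristic 0.
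\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An isomorphism of schemes $X\cong Y$ induces a homeomorphism of the underlying spaces $|X|$ and $|Y|$. When does every homeomorphism arise this way? Some restrictions are needed: all irreducible complex curves are homeomorphic, and both the normalization of a cusp and the Frobenius map are homeomorphisms. We prove the following.

\begin{thm}\label{main.thm}
Let $X$ and $Y$ be normal, projective, geometrically irreducible varieties over fields $K$ and $L$ of characteristic 0, with $\dim X\geq 3$. Then every homeomorphism $\Phi:|X|\to |Y|$ underlies an isomorphism of schemes. Equivalently, $\Phi$ is obtained from a field isomorphism $\sigma:K\cong L$, followed by an isomorphism of $L$-varieties $X\times_{K,\sigma}L\cong Y$.
\end{thm}

This contains the main theorem of Koll\'ar \cite[Thm.2]{Kol20}, which assumes that $\dim X\geq 4$, or that $\dim X\geq 3$ and $K,L$ are finitely generated. His proof first recovers ampleness and proportionality of divisor classes. It then recovers residue fields, transversality, degrees, pencils and finally linear equivalence. The last step is the theorem of Lieblich and Olsson \cite{LO19}, which rests on a generic form of the fundamental theorem of projective geometry. See \cite{Ces21} for a survey.

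The work of Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS20, KLOS23} also goes through linear equivalence, and it reaches dimension 2 over uncountable fields of characteristic 0. Castle and O'Gorman \cite{CO26} use the Zilber trichotomy to treat quasi-projective varieties in every characteristic, over uncountable, algebraically closed fields. For 3-folds over a field such as $\bar{\mathbb Q}$, Theorem~\ref{main.thm} appears to be new. Our argument does not apply to surfaces.

The proof below uses none of these works. The results that it does use are stated in Section~\ref{background.sec}.

\begin{say}[Terminology and notation]\label{notation.say}
Varieties are integral, but need not be geometrically irreducible. Throughout, $X,Y,\Phi$ are as in (\ref{main.thm}) and $n=\dim X=\dim Y$. Note that $K$ is algebraically closed in $K(X)$, and $L$ in $L(Y)$.

For a point or a subset $Z$ of $X$ we write $Z':=\Phi(Z)$. We often choose $Z'\subset Y$ first, and then $Z$ denotes its preimage. Intersections and zero sets are set-theoretic. $\Phi$ preserves irreducibility and dimension, so it is a bijection on prime divisors.

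$\Zero(f)$ and $\Pole(f)$ are the supports of the divisors of zeros and poles of a rational function $f$. Suppose that $f$ is regular at the generic point of a subvariety $W$. We say that $f$ is {\it constant on} $W$ if $f|_W$ is algebraic over the base field, and that $f$ {\it varies on} $W$ otherwise. If $f|_W$ equals an element $a$ of the base field, then $f$ {\it takes the value $a$ on} $W$.

{\it Almost all} means all but finitely many. A {\it general} section or hyperplane is one that is defined over the base field and lies in a suitable dense, open set.
\end{say}

\medskip
{\bf Introduction to Sections~\ref{moving.sec}--\ref{function.sec}}
\medskip

We construct an isomorphism $K(X)\cong L(Y)$ directly, in the order
$$
\mbox{pencils}\ \longrightarrow\ \mbox{base field}\ \longrightarrow\ \mbox{function field}.
$$
The main point is that $\Phi$ respects the fibers of suitable rational functions.

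\begin{prop}\label{key.prop}
Let $A$ be an ample line bundle on $X$ and $s_1,s_2\in H^0(X,A)$ sections whose zero sets are distinct prime divisors $H_1,H_2$. Assume that there is a $g\in L(Y)$ with $\Zero(g)=H'_1$ and $\Pole(g)=H'_2$.

If $s_1/s_2$ takes a value in $K^\times$ on a prime divisor $D$, then $g$ is constant on $D'$.
\end{prop}

Since $H'_1\cap D'=H'_2\cap D'$, the function $g|_{D'}$ is a unit outside this set. If the set is irreducible and $D'$ is generically smooth along it, such a unit must be constant. The trouble is that we have no control over the singularities of $D'$. So we replace $s_1,s_2$ by
$$
s_1^m+w\quad\mbox{and}\quad s_2^m+w,
$$
where $w$ is a general section that vanishes on an auxiliary divisor $Z$. If $s_1=s_2$ on $D$, then the new sections also agree on $D$, and their zero set on $D$ is in general position. Nothing changes on $Z$, which lets us return to $g$ along $Z'\cap D'$.

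We prove (\ref{key.prop}) in Section~\ref{moving.sec}. In Section~\ref{pencil.sec} we deduce that many $f\in K(X)$ have a partner $f'\in L(Y)$ with the same fibers. Partners of $x$, $y$ and $x/y$ satisfy the expected relation. This gives a functional equation, whose solution is an embedding $K\to L$ (Section~\ref{base.sec}). In Section~\ref{function.sec} we extend $f\mapsto f'$ to all of $K(X)$.

\begin{say}[Sources of the ideas]
Several ingredients are taken from \cite{Kol20}. A section is essentially determined by an irreducible zero set \cite[Sec.7]{Kol20}. Proportionality of divisor classes can be tested on a general hyperplane section \cite[Sec.8]{Kol20}. A pencil with a smooth base point is parametrized by a curve of genus 0; this classical fact is used in \cite[Sec.12]{Kol20}. The proof of (\ref{key.prop}) is a variant of the linkage of \cite[Sec.9]{Kol20}. There one glues sections on subvarieties that meet in finitely many points. Here we glue on two divisors, and we choose one of them generally in $Y$ instead of in $X$.

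Pencils are central in \cite{Kol20, KLOS20}, and the split points in (\ref{geom.irred.lem}) are a simple case of those in \cite[Sec.11]{Kol20}. The idea of recovering addition in a function field from multiplication and 1-dimensional subfields is due to Bogomolov and Tschinkel \cite{BT09}; see also \cite{CP18}.
\end{say}

\section{Moving zeros and poles}\label{moving.sec}

\begin{say}[Proof of (\ref{key.prop})]
After scaling $s_2$ we may assume that $s_1|_D=s_2|_D$. Note that $D\neq H_1,H_2$. Suppose that $g$ varies on $D'$.

\medskip
{\it Step 1: A general choice in $Y$.} Let $Z'\subset Y$ be a general hyperplane section. Then (\ref{lef.cor}) applies to $Z'$ and, by (\ref{bertini.say}), the sets
$$
H'_1\cap Z',\quad H'_2\cap Z'\quad\mbox{and}\quad P':=D'\cap Z'
$$
are irreducible of dimension $n-2$. The nonempty closed fibers of $g$ on $D'\setminus(H'_1\cup H'_2)$ have dimension $n-2\geq 1$, so a general $Z'$ meets any 2 given ones. Thus
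\begin{equation}\label{varies.eq}
P'\not\subset H'_1\cup H'_2\quad\mbox{and}\quad g \mbox{ varies on } P'.
\end{equation}

{\it Step 2: A general choice in $X$.} Let $I_Z$ be the ideal sheaf of the prime divisor $Z\subset X$. Fix $m$ so large that $H^0(X,A^m\otimes I_Z)$ embeds $X\setminus Z$ into a projective space. For a general $w\in H^0(X,A^m\otimes I_Z)$ set $U_i:=(s_i^m+w=0)$. Then
\begin{equation}\label{traces.eq}
U_i\cap Z=H_i\cap Z\quad\mbox{and}\quad U_1\cap D=U_2\cap D=:T.
\end{equation}
Up to a scalar, $s_i^m+w$ is a general element of $Ks_i^m+H^0(X,A^m\otimes I_Z)$. So $U_i\setminus Z$ and $T\setminus Z$ are irreducible by (\ref{bertini.say}). As $Z\not\subset U_i$, the $U_i$ are prime divisors. The set $T$ has pure dimension $n-2$, while $T\cap Z=H_1\cap P$ has smaller dimension by (\ref{varies.eq}). Thus $T$ is irreducible and its generic point is not in $Z$.

We may also assume that $U_1$ avoids those generic points of $\Phi^{-1}(\Sing D')$ that are not in $Z$. Since $\dim \Sing D'\leq n-2$, this implies that $T'\not\subset\Sing D'$.

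\medskip
{\it Step 3: Conclusion.} By (\ref{traces.eq}) and (\ref{lef.cor}) there are $\phi_1,\phi_2\in L(Y)^\times$ that are constant on $Z'$ and satisfy $\dv\phi_i=b_iU'_i-a_iH'_i$ with $a_i,b_i>0$. Replacing $g,\phi_1,\phi_2$ by positive powers, we may assume that $\dv g=a_1H'_1-a_2H'_2$. Then
$$
h:=g\phi_1/\phi_2\quad\mbox{has divisor}\quad b_1U'_1-b_2U'_2.
$$
So $h$ restricts to a unit on $D'\setminus T'$, and it is constant on $D'$ by (\ref{unit.lem}).

By (\ref{varies.eq}) and (\ref{traces.eq}), the generic point of $P'$ lies on none of the $H'_i,U'_i$, so $h,\phi_1,\phi_2$ are units there. Each of them is constant on $D'$ or on $Z'$, hence on $P'$. Therefore $g=h\phi_2/\phi_1$ is constant on $P'$, contradicting (\ref{varies.eq}). \qed
\end{say}

\section{Pencils}\label{pencil.sec}

In order to use (\ref{key.prop}) we need to know that $g$ exists. We ensure this by working with divisors that all have the same intersection with one fixed divisor.

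\begin{say}[Admissible sections]\label{adm.say}
Fix a very ample line bundle $A$ on $X$ and a section $s_0$ whose zero set $H_0$ is a prime divisor. Fix a general hyperplane section $Z'_0\subset Y$. Then (\ref{lef.cor}) applies to $Z'_0$, and $B':=H'_0\cap Z'_0$ is irreducible, has dimension $n-2$ and is not contained in $\Sing Y$. For $m\gg 1$ the space
$$
V:=Ks_0^m+H^0(X,A^m\otimes I_{Z_0})
$$
embeds $X\setminus Z_0$. By (\ref{bertini.say}) there is a dense, open, scaling invariant subset $G\subset V_{\bar K}$ such that every $s\in G$ restricts to a nonzero multiple of $s_0^m$ on $(Z_0)_{\bar K}$ and has irreducible zero set in $X_{\bar K}$.

We call the elements of $V\cap G$ {\it admissible sections.} An {\it admissible function} is a quotient $f=s/t$ of linearly independent admissible sections. Such an $f$ has both zeros and poles, so the prime divisors $(s=0)$ and $(t=0)$ are different.

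Let $c\in\PP^1_K$ be a closed point, defined by an irreducible binary form $\pi_c$, and set $D_c:=(\pi_c(s,t)=0)$. Thus $D_a=\Zero(f-a)$ for $a\in K$ and $D_\infty=\Pole(f)$. The $D_c$ cover the closed points of $X$, and no 2 of them have a common component.

We call $c$ {\it good} if the linear factors of $\pi_c(s,t)$ over $\bar K$ are in $G$. Almost all $c$ are good, including $0$ and $\infty$. The factors are Galois conjugate, hence
\begin{equation}\label{good.eq}
D_c \mbox{ is a prime divisor and } D_c\cap Z_0=B \quad\mbox{for every good } c.
\end{equation}
\end{say}

\begin{lem}\label{pencil.lem}
Let $f$ be an admissible function. There is a smooth, projective, geometrically irreducible $L$-curve $C$ of genus 0, a dominant map $\rho:Y\map C$ and a bijection $\tau$ from the good points onto almost all closed points of $C$, such that $D'_c=\Supp\rho^*\tau(c)$ for every good $c$.
\end{lem}

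Proof. Let $c\neq\infty$ be good. By (\ref{good.eq}) and (\ref{lef.cor}) there is a $g_c\in L(Y)$ with $\Zero(g_c)=D'_c$ and $\Pole(g_c)=D'_\infty$. Apply (\ref{key.prop}) to the sections $\pi_c(s,t)$ and $t^{\deg c}$. For every good $a\in K$ other than $c$, their quotient takes the value $\pi_c(a,1)\neq 0$ on $D_a$, so $g_c$ is constant on $D'_a$. By (\ref{contract.lem}), $g_c$ is algebraic over $L(g_0)$.

Let $C$ be the smooth, projective curve whose function field is the algebraic closure of $L(g_0)$ in $L(Y)$. It is geometrically irreducible. The map $\rho:Y\map C$ is a morphism on an open set $Y^\circ$ whose complement has codimension $\geq 2$, so divisors can be pulled back. For a closed point $q\in C$ we have $\rho^*q\neq 0$, since a function whose only pole is $q$ must have a pole on $Y$. The $\rho^*q$ have no common components. Therefore $g_c\in L(C)$ has a single zero $\tau(c)$ on $C$, and $g_0$ has a single pole $\tau(\infty)$. This defines an injection $\tau$ with $D'_c=\Supp\rho^*\tau(c)$.

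If $q$ is not in the image of $\tau$, then the closed points of $\rho^{-1}(q)\subset Y^\circ$ lie on the finitely many $D'_c$ for which $c$ is not good. So there are only finitely many such $q$.

Finally, $B'\subset D'_c$ for every good $c$, so $\rho$ is not defined at any point of $B'$. Since $B'\not\subset\Sing Y$, the genus of $C$ is 0 by (\ref{weil.say}). \qed

\medskip
Next we check that $\tau$ sends $K$-points to $L$-points. This step is not needed if $L$ is algebraically closed.

\begin{lem}\label{geom.irred.lem}
If $W$ is the zero set of an admissible section, then $W'$ is geometrically irreducible.
\end{lem}

Proof. Take general $s,t\in V$. Then $f=s/t$ is admissible and varies on $W$. Since $W\setminus Z_0$ is geometrically irreducible, (\ref{bertini.say}) shows that $(D_c\cap W)\setminus Z_0$ is irreducible for almost all closed points $c$.

Let $\rho,\tau$ be as in (\ref{pencil.lem}), and let $W^\circ\subset (W'\cap Y^\circ)\setminus Z'_0$ be a nonempty, normal, open subset. For good $c$, the fiber of $\rho:W^\circ\to C$ over $\tau(c)$ is $D'_c\cap W^\circ$. Hence almost all closed fibers are irreducible or empty. The sets $D'_c\cap W^\circ$ are nowhere dense and cover the closed points of $W^\circ$. So infinitely many of them are nonempty, and $W^\circ\to C$ is dominant.

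Let $L_1=L(\alpha)$ be the algebraic closure of $L$ in $L(W')$. As $W^\circ$ is normal, $\rho$ factors as
$$
W^\circ\to C_{L_1}\to C,
$$
and the image of the first map contains almost all points. The curve $C$ has infinitely many closed points $q$ whose residue field contains a copy of $L_1$. Indeed, fix a finite map $C\to\PP^1_L$ and take points above $\alpha+j$ for $j\in{\mathbb Z}$. If $L_1\neq L$, then each such $q$ has at least 2 preimages in $C_{L_1}$. The fiber of $W^\circ\to C$ is then disconnected over almost all of these $q$, a contradiction. So $L_1=L$. \qed

\begin{defn}\label{partner.defn}
A {\it partner} of an admissible function $f$ is a function $f'\in L(Y)\setminus L$, together with a map $\sigma_f$ from a cofinite subset of $K^\times$ to $L$, such that
\begin{enumerate}
\item $\Zero(f')=\Zero(f)'$ and $\Pole(f')=\Pole(f)'$, and
\item $\Zero\bigl(f'-\sigma_f(a)\bigr)=\Zero(f-a)'$ whenever $\sigma_f(a)$ is defined.
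\end{enumerate}
The sets $\Zero(f-a)$ for $a\in K$ are distinct, so $\sigma_f$ is injective and nowhere 0. We may multiply $f'$ and $\sigma_f$ by the same element of $L^\times$.
\end{defn}

\begin{cor}\label{partner.cor}
Every admissible function has a partner.
\end{cor}

Proof. Use (\ref{pencil.lem}). For a good $a\in K\cup\{\infty\}$, the divisor $D'_a$ is geometrically irreducible by (\ref{geom.irred.lem}), so its image $\tau(a)$ is an $L$-point. Thus $C\cong\PP^1_L$. Let $f'$ be a coordinate on $C$ with zero $\tau(0)$ and pole $\tau(\infty)$, and set $\sigma_f(a):=f'(\tau(a))$. \qed

\section{The base field}\label{base.sec}

\begin{lem}\label{product.lem}
Let $s_1,s_2,t$ be admissible sections such that $x=s_1/t$ and $y=s_2/t$ are algebraically independent over $K$. Set $z=s_1/s_2$ and choose any partners of $x,y,z$. Then there is an $e\in L^\times$ and a nonzero polynomial $Q$ over $K$ such that, whenever $Q(a,b)\neq 0$, both sides of
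\begin{equation}\label{funct.eq}
\sigma_x(a)=e\cdot\sigma_y(b)\cdot\sigma_z(a/b)
\end{equation}
are defined and equal.
\end{lem}

Proof. Set $U:=X\setminus(s_1s_2t=0)$. Then $x,y,z$ are units on $U$ and $x',y',z'$ are units on $U'$. Choose $Q$ such that $Q(a,b)\neq 0$ implies that
$$
\alpha:=\sigma_x(a),\quad \beta:=\sigma_y(b),\quad \gamma:=\sigma_z(a/b)
$$
are defined and $(a,b)$ is in the image of $(x,y):U\to\Aff^2_K$. Since $x=yz$, any 2 of the equations $x=a$, $y=b$, $z=a/b$ imply the third on $U$. Applying $\Phi$, we get that
\begin{equation}\label{two.eq}
\mbox{any 2 of } x'=\alpha,\ y'=\beta,\ z'=\gamma \mbox{ define the same nonempty subset of } U'.
\end{equation}
As $(a,b)$ varies, infinitely many $\alpha$ occur, each with infinitely many $\beta$. So the pairs $(\alpha,\beta)$ are Zariski dense in $\Gm^2$, and the same holds for $(\alpha,\gamma)$ and $(\beta,\gamma)$. In particular, $x',y'$ are algebraically independent.

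Take positive multiples of $\dv x'$ and $\dv y'$ that have the same polar part. Their difference is a divisor of degree 0, supported on the 2 components of $\dv z'$ and with the same signs. It is therefore a positive rational multiple of $\dv z'$. Thus
$$
(x')^i=e\cdot(y')^j(z')^k
$$
for some $e\in L^\times$ and positive integers with $\gcd(i,j,k)=1$. This equation defines a geometrically irreducible surface $S\subset\Gm^3$, and the image of $(x',y',z'):U'\to S$ contains a dense, open subset.

The projection of $S$ to the first 2 coordinates is finite and \'etale of degree $k$. Hence, for $(\alpha,\beta)$ in a dense, open set, $z'$ has $k$ different values on the $\bar L$-points of $(x'=\alpha,\ y'=\beta)\subset U'$. So $k=1$ by (\ref{two.eq}). The other 2 projections give $i=j=1$. Now evaluate $x'=ey'z'$ on the set in (\ref{two.eq}). \qed

\begin{prop}\label{sigma.prop}
There is a field embedding $\sigma:K\to L$ and a set $\mathcal F$ of admissible functions that generates $K(X)$ over $K$, such that every $x\in\mathcal F$ has a partner with $\sigma_x(a)=\sigma(a)$ for almost all $a$.
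\end{prop}

Proof. Fix an admissible function $y=s_2/t$ and a partner of it. Let $\mathcal F$ be the set of those $s/t$, with $s$ admissible, that are transcendental over $K(y)$. Since $V/t$ generates $K(X)$, the last condition excludes only a proper subspace of $V$. So $\mathcal F$ spans $V/t$ and generates $K(X)$.

\medskip
{\it Multiplication.} Take $x\in\mathcal F$ with any partner, and let $Q$ be as in (\ref{product.lem}). Let $\Sigma\subset K$ be the finite set of those $a$ for which $Q(a,\cdot)$ is identically 0. Let $\lambda\in K^\times$ and $a,\lambda a\notin\Sigma$. Comparing (\ref{funct.eq}) at $(a,b)$ and at $(\lambda a,\lambda b)$ gives that
$$
\frac{\sigma_x(\lambda a)}{\sigma_x(a)}=\frac{\sigma_y(\lambda b)}{\sigma_y(b)}
\quad\mbox{for almost all } b.
$$
So the right hand side has the same value for almost all $b$; call it $\sigma(\lambda)$. This defines a homomorphism $\sigma:K^\times\to L^\times$ that does not depend on $x$. The left hand side shows that $\sigma$ is injective and that
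\begin{equation}\label{prop.eq}
\sigma_x/\sigma \mbox{ is constant outside a finite set.}
\end{equation}
After scaling the partner, this constant is 1. It remains to prove that $\sigma$, extended by $\sigma(0)=0$, is additive.

\medskip
{\it Addition.} Take $x=s/t\in\mathcal F$, with its partner scaled as above. Choose $d\in K^\times$ such that $dt-s$ is admissible and $\sigma_x(d)=\sigma(d)$. Then $d-x\in\mathcal F$ has the partner $\sigma(d)-x'$, with $\sigma_{d-x}(d-a)=\sigma(d)-\sigma_x(a)$. By (\ref{prop.eq}) there is a $\kappa\in L^\times$ such that $\kappa\sigma(d-a)=\sigma(d)-\sigma(a)$ for almost all $a$. Setting $a=db$ we get that
$$
\kappa\sigma(1-b)=1-\sigma(b)\quad\mbox{for almost all } b.
$$
Using this for both $b$ and $1-b$ gives $(\kappa^2-1)\sigma(b)=\kappa-1$. Since $\sigma$ is injective, $\kappa=1$. Therefore $\sigma(u-v)=\sigma(u)-\sigma(v)$ whenever $u\neq 0$ and $v/u$ is outside a fixed finite set. For arbitrary distinct $u,v\in K^\times$, a general $w\in K$ gives that
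$$
\sigma(u-v)=\sigma(u-w)-\sigma(v-w)=\sigma(u)-\sigma(v).
$$
The remaining cases are trivial, as $\sigma(-1)=-1$ by injectivity. \qed

\section{The function field}\label{function.sec}

\begin{defn}\label{match.defn}
Let $\sigma$ be as in (\ref{sigma.prop}). We say that $f'\in L(Y)$ {\it matches} $f\in K(X)\setminus K$ if the following holds for almost all $a\in K$: if $f$ takes the value $a$ on a prime divisor $D$, then $f'$ takes the value $\sigma(a)$ on $D'$. The match of $a\in K$ is defined to be $\sigma(a)$.

A match is unique, since 2 of them agree on infinitely many prime divisors. Let $M\subset K(X)$ be the set of functions that have a match, and denote the match of $f$ by $\theta(f)$. By (\ref{sigma.prop}), $\mathcal F\subset M$. If $f\in M\setminus\{0\}$ and $a\in K$, then $f+a$, $af$ and $1/f$ are matched by $\theta(f)+\sigma(a)$, $\sigma(a)\theta(f)$ and $1/\theta(f)$.
\end{defn}

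The definition allows exceptional divisors, but the next lemma applies to all $D$.

\begin{lem}\label{dense.lem}
Let $x,y\in M$ vary on a prime divisor $D$, and assume that $y|_D=R(x|_D)$ for a 1-variable rational function $R$ over $K$. Then $\theta(x),\theta(y)$ vary on $D'$ and $\theta(y)|_{D'}=R^\sigma\bigl(\theta(x)|_{D'}\bigr)$, where $R^\sigma$ is obtained by applying $\sigma$ to the coefficients.
\end{lem}

Proof. For almost all $a\in K$ there is a point $p_a\in D$, of codimension 2 in $X$, at which $x$ and $y$ are regular with values $a$ and $R(a)$. It lies on a component of $\Zero(x-a)$ and on a component of $\Zero(y-R(a))$.

The maps $\theta(x),\theta(y):Y\map\PP^1$ are morphisms outside a closed set of codimension $\geq 2$, which contains only finitely many of the $p'_a$. Also, $R$ is not constant, so it is finite-to-one. Thus, for almost all $a$, the values of $\theta(x)$ and $\theta(y)$ at $p'_a$ are $\sigma(a)$ and $\sigma(R(a))=R^\sigma(\sigma(a))$. These $p'_a$ are infinitely many codimension 1 points of $D'$, so they are dense in $D'$. Both claims follow. \qed

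\begin{prop}\label{theta.prop}
$M=K(X)$ and $\theta:K(X)\to L(Y)$ is a field embedding. Moreover, $\theta(\mm_D)\subset\mm_{D'}$ for every prime divisor $D$, where $\mm_D$ is the maximal ideal of the local ring $\OO_{X,D}$.
\end{prop}

Proof. First let $x,y\in M$ be algebraically independent over $K$. By (\ref{contract.lem}), for almost all $c\in K$, both $x$ and $y$ vary on every prime divisor $D$ on which $x+y$ takes the value $c$. By (\ref{dense.lem}) with $R(u)=c-u$, the function $\theta(x)+\theta(y)$ takes the value $\sigma(c)$ on $D'$. So it matches $x+y$. Using $R(u)=c/u$ we see in the same way that $\theta(x)\theta(y)$ matches $xy$.

Next let $x,y\in M\setminus K$ be arbitrary. Since $n\geq 3$, some $z\in\mathcal F$ is transcendental over $K(x,y)$. By the first case, $\theta(x)+\theta(z)+\theta(y)$ matches $(x+z)+y$. If $x+y\notin K$, apply the first case once more, to $x+y+z$ and $-z$. If $x+y\in K$, use that $\theta(z)+\sigma(x+y)$ also matches $x+y+z$. Either way, $\theta(x)+\theta(y)$ matches $x+y$. The same argument with $(xz)y$ and $1/z$ handles products. Thus $M$ is a field and $\theta$ is a homomorphism. Since $M$ contains $K$ and $\mathcal F$, it equals $K(X)$.

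Finally let $f\in\mm_D$. Choose any $x$ that varies on $D$ and apply (\ref{dense.lem}) to $x$ and $x+f$, with $R(u)=u$. We get that $\theta(f)$ vanishes on $D'$. \qed

\begin{say}[Proof of (\ref{main.thm})]
The assumptions are symmetric in $X$ and $Y$. So (\ref{theta.prop}), applied to $\Phi^{-1}$, gives an embedding $\eta:L(Y)\to K(X)$ with $\eta(\mm_{D'})\subset\mm_D$ for every $D$.

Set $\psi:=\eta\circ\theta$ and take $f\in K(X)\setminus K$. For each $j\in{\mathbb Z}$ choose a prime divisor $D_j$ such that $f-j\in\mm_{D_j}$. Then $\psi(f)-j=\psi(f-j)\in\mm_{D_j}$ as well. Thus $\psi(f)-f$ vanishes on the infinitely many $D_j$, hence $\psi(f)=f$. Such $f$ generate $K(X)$ additively, so $\psi$ is the identity. By symmetry, $\theta$ and $\eta$ are inverse isomorphisms, and $\theta(\mm_D)=\mm_{D'}$.

A valuation ring of a field is determined by its maximal ideal, so $\theta(\OO_{X,D})=\OO_{Y,D'}$. Since $X$ and $Y$ are normal, for every nonempty open $U\subset X$ we get that
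$$
\theta\bigl(\OO_X(U)\bigr)=\bigcap_{D\cap U\neq\emptyset}\theta(\OO_{X,D})
=\bigcap_{D'\cap U'\neq\emptyset}\OO_{Y,D'}=\OO_Y(U').
$$
Thus $(\Phi,\theta^{-1})$ is an isomorphism of schemes. Taking $U=X$ shows that $\sigma=\theta|_K$ maps $K$ onto $L$. \qed
\end{say}

\section{Background results}\label{background.sec}

In this section $k$ is a field of characteristic 0. A dense, open subset of an affine or projective space over $\bar k$ contains $k$-points, so general choices can be made over $k$.

\begin{say}[Bertini's theorem]\label{bertini.say}
Let $W$ be a $k$-variety of dimension $\geq 2$. Let $V$ be a finite dimensional space of sections of a line bundle that embeds $W$ as a locally closed subvariety of a projective space. Then, for every $s$ in a dense, open, scaling invariant subset of $V_{\bar k}$, the set $(s=0)$ meets each irreducible component of $W_{\bar k}$ in an irreducible subset of codimension 1; see \cite[Thm.6.3]{Jou83}.

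If $s$ is defined over $k$, then these subsets are Galois conjugate, so $(s=0)\subset W$ is irreducible. For a general $s$, the set $(s=0)$ also avoids any given finite set of points of $W$, closed or not, and meets any given locally closed subset of positive dimension.
\end{say}

\begin{say}[Maps to curves]\label{weil.say}
A rational map from a smooth variety to an Abelian variety is a morphism \cite[Thm.3.1]{Mil86}. The same holds for rational maps to a smooth, projective, geometrically irreducible curve of genus $\geq 1$, since over $\bar k$ such a curve embeds into its Jacobian.
\end{say}

\begin{lem}\label{contract.lem}
Let $x,y$ be rational functions on a $k$-variety $W$ that are algebraically independent over $k$. Then there are only finitely many prime divisors on which both are constant.
\end{lem}

Proof. On a dense, open subset of $W$, the map $(x,y)$ is a morphism to $\Aff^2$ whose closed fibers have codimension 2. The divisors in question lie in the complement of this subset. \qed

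\begin{lem}\label{unit.lem}
Let $W$ be a projective $k$-variety and $T\subset W$ a prime divisor such that $T\not\subset\Sing W$. Then every unit on $W\setminus T$ is algebraic over $k$.
\end{lem}

Proof. The normalization of $W$ has exactly one prime divisor over $T$. The divisor of the unit is a multiple of it and has degree 0, so it is 0. Thus the unit is a global regular function on the normalization. \qed

\begin{thm}\cite[Thm.1]{RS06}\label{lef.thm}
Let $W\subset\PP^N_{\bar k}$ be a normal, projective variety of dimension $\geq 3$. For all hyperplanes $H$ in a dense, open set, $W\cap H$ is integral and regular in codimension 1, and the restriction map $\Cl(W)\to\Cl(W\cap H)$ is injective. \qed
\end{thm}

\begin{cor}\label{lef.cor}
A general hyperplane section $Z'\subset Y$ has the following property. Let $E_1,E_2\subset Y$ be any prime divisors such that $E_1\cap Z'=E_2\cap Z'$ is irreducible of dimension $n-2$. Then there is a $\phi\in L(Y)^\times$ that is constant on $Z'$ and satisfies $\dv\phi=e_1E_1-e_2E_2$ for some $e_1,e_2>0$.
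\end{cor}

Proof. Choose $Z'$ such that (\ref{lef.thm}) holds for $Z'_{\bar L}\subset Y_{\bar L}$. The restrictions $E_i|_{Z'}$ are positive multiples of the same prime divisor $T\subset Z'$. So $E:=e_1E_1-e_2E_2$ restricts to 0 for suitable $e_i>0$, and $E$ is principal over $\bar L$. By flat base change $H^0(Y,\OO_Y(E))\neq 0$. As $E$ has degree 0, it is the divisor of some $\phi\in L(Y)^\times$. This $\phi$ restricts to a unit on $Z'\setminus T$, so it is constant on $Z'$ by (\ref{unit.lem}). \qed

\end{document}
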